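# The exact rate of mean curvature motion for denoising smooth images

Claude

*Autonomous unpublished manuscript*

## Abstract

Mean curvature motion is a standard nonlinear method of image denoising, but its bias, variance and rate of convergence have been unknown even for smooth images. We determine them for images observed on an $n\times n$ grid with independent symmetric errors, which need not have any moments. At a regular point of a twice continuously differentiable image, the flow stopped at time $t$ is asymptotically normal, with bias proportional to $t$ and variance of order $n^{-9/7}t^{-1/2}$. Over Hölder classes of order $\beta\in(1,2]$, the optimally stopped flow has risk of exact order $n^{-18\beta/(14\beta+7)}$. For all $\beta\ge2$ the order is $n^{-36/35}$, whereas the heat equation attains $n^{-4/3}$. The proof reduces the flow to a kernel average of the area under a fractal percolation front.

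## 1. Introduction

Nonlinear partial differential equations have been used to restore noisy images since the early 1990s. A central example is mean curvature motion, which moves each level line with speed equal to its curvature, and so smooths along level lines without smoothing across them. It underlies the method of Alvarez et al. (1992), and it is the basic contrast-invariant equation in the axiomatic theory of Alvarez et al. (1993). It is also the continuous limit of iterated median filtering.

The deterministic theory of this equation is well developed. Existence and uniqueness are due to Evans and Spruck (1991) and Chen et al. (1991). The motion of a single level line was described by Gage and Hamilton (1986) and Grayson (1987), and Ciomaga and Morel (2013) related it to the evolution of a digital image. Statistical results concern simpler filters. Koch (1996) showed that a single median filter converges at the same rates as a linear filter on smooth functions. Arias-Castro and Donoho (2009) analysed one and two passes of the median on images with edges. They posed the decision-theoretic analysis of nonlinear equations, with mean curvature motion as the leading example, as a challenge for mathematical statistics.

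The obstacle is that the equation cannot be linearized around the true image. When the noise level per pixel is fixed, the gradient of the data is dominated by noise, and the level lines are fractal curves accompanied by many small loops. To our knowledge, it is therefore open what bias and variance the flow has on a smooth image, how long it should be run, and whether it matches a linear smoother.

We answer these questions. We first prove a central limit theorem that identifies the bias and the order of the variance. We then find the exact order of the worst-case risk of the optimally stopped flow over every Hölder class of order $\beta>1$, with no logarithmic gaps. The rate is polynomially slower than the minimax rate for every such $\beta$, and it does not improve beyond $\beta=2$.

Two lines of earlier work enter the proof. A level line of a noisy slope is a front of gradient percolation. This model was introduced by Sapoval et al. (1985), and the exponent $4/7$ for the width of the front was proved by Nolin (2008a). In the physics of coarsening, Arenzon et al. (2007) had already combined curvature flow with percolation. On the analytic side, Nara and Taniguchi (2007) showed that the curvature flow of a bounded smooth graph follows the heat equation up to an error $O(t^{-1/2})$. Our main technical step is a local version of this estimate for curves that are far from being graphs. It uses a two-point maximum principle in the spirit of Huisken (1998); see Lauer (2013) for another way of straightening rough curves.

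## 2. The family of curvature motion estimators

Let $f:[0,1]^2\to\mathbb R$ be the unknown image. We observe
$$
Y_i=f(i/n)+\epsilon_i,\qquad i\in\{0,\dots,n\}^2. \tag{1}
$$
Cut every cell of the grid along its diagonal parallel to $(1,1)$. The resulting graph is a piece of the triangular lattice. Let $u_0$ be the continuous function that is affine on each triangle and satisfies $u_0(i/n)=Y_i$. Extend it to the plane by even reflections. The estimator with stopping time $t\ge0$ is $\widehat f_t=u(t,\cdot)$, where $u$ is the unique bounded uniformly continuous viscosity solution of
$$
\partial_tu=|\nabla u|\,\operatorname{div}\Big(\frac{\nabla u}{|\nabla u|}\Big),\qquad u(0,\cdot)=u_0. \tag{2}
$$
The quantity $t^{1/2}$ plays the role of a bandwidth. Equation (2) is invariant under rigid motions, under parabolic rescaling, and under the maps $u\mapsto\pm u+c$.

By a *smooth region* we mean a compact set bounded by one smooth Jordan curve. For such a set $D$, let $D_t$ be the region obtained by moving its boundary by the curve shortening flow $\partial_t\gamma=\partial_s^2\gamma$, where $s$ is arclength. We use two classical facts.

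**(F1)** (Gage and Hamilton, 1986; Grayson, 1987.) A smooth Jordan curve stays smooth and embedded until it shrinks to a point. Its length decreases, and the enclosed area decreases at rate $2\pi$. Disjoint curves stay disjoint, and a curve stays in any closed convex set that contains it initially.

**(F2)** (Evans and Spruck, 1991; Chen et al., 1991; Giga, 2006.) Suppose that $u(t_0,\cdot)\le c$ on a compact set bounded by finitely many disjoint smooth Jordan curves. Then $u(t_0+t,\cdot)\le c$ on the set bounded by the evolved curves, for as long as they all exist.

## 3. Asymptotic properties

We begin with a deterministic observation: small components of a level set disappear without affecting the rest, however numerous they are.

**Proposition 1.** *Suppose that $u_0$ vanishes at no vertex. Let $O$ be an open Jordan domain and $D\subset O$ a smooth region. Assume that every component of $\{u_0\ge0\}$ that meets $O$ has diameter at most $d$, and that the components meeting $D$ lie in $O$. Then $u(t,\cdot)<0$ on $D_t$ for all $t\ge d^2$.*

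We make one assumption on the noise.

**(A1)** The errors are independent and identically distributed, and symmetric about zero. They have a Lebesgue density that is bounded away from zero and infinity in a neighbourhood of zero.

This covers the Gaussian, uniform, Laplace and Cauchy laws.

### 3.1 Limit distribution

**Theorem 1.** *Assume (A1). Let $f\in C^2([0,1]^2)$, let $z_0\in(0,1)^2$ satisfy $\nabla f(z_0)\ne0$, and let $e$ be a unit vector orthogonal to $\nabla f(z_0)$. Suppose that $t=t_n$ satisfies $n^{-6/7+\eta}\le t\le Kn^{-18/35}$ for some fixed $\eta,K>0$. Then there are numbers $s_n>0$ such that*
$$
\frac{\widehat f_t(z_0)-f(z_0)-t\,e^\top\nabla^2f(z_0)\,e}{s_n}\ \xrightarrow{\ d\ }\ N(0,1).
$$
*For all large $n$ they satisfy*
$$
c_1\le\frac{s_n^2}{|\nabla f(z_0)|^{2/7}\,n^{-9/7}\,t^{-1/2}}\le c_2,
$$
*where $c_1,c_2>0$ depend only on the error law.*

The bias is the one that (2) produces on the noiseless image. The variance has a different origin, which can be described informally as follows. Let $g=|\nabla f(z_0)|/n$ be the slope per pixel. A level line of the data fluctuates in a band of width $\xi=g^{-4/7}$ pixels and decorrelates over the same distance. The flow averages these fluctuations along a length of $H=nt^{1/2}$ pixels. The position of the line then has variance of order $\xi^3/H$, and the grey level has variance of order $g^2\xi^3/H$.

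The variance thus decays like the inverse of the bandwidth, as it does for a one-dimensional smoother. It also grows with the slope of the image.

### 3.2 Rates of convergence

For $\beta>1$, let $\mathcal H(\beta,M)$ be the Hölder ball of radius $M>0$ on $[0,1]^2$. Its members have all derivatives of order at most $k=\lceil\beta\rceil-1$ bounded by $M$, and those of order $k$ are $(\beta-k)$-Hölder with constant $M$. Since the errors may have no moments, we use the risk
$$
R_n(t,f,z)=\mathbb E\min\{|\widehat f_t(z)-f(z)|^2,1\}.
$$

**Theorem 2.** *Assume (A1). Let $\beta>1$, $b=\min\{\beta,2\}$ and $z_0\in(0,1)^2$. Then*
$$
\inf_{t\ge0}\ \sup_{f\in\mathcal H(\beta,M)}R_n(t,f,z_0)\asymp n^{-18b/(14b+7)},
$$
*and this order is attained by $t=n^{-18/(14b+7)}$. In particular, the order is $n^{-36/35}$ for every $\beta\ge2$.*

The same rate holds for the integrated risk.

**Corollary 1.** *Assume (A1). For $1<\beta\le2$ and every closed square $B\subset(0,1)^2$,*
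$$
\inf_{t\ge0}\ \sup_{f\in\mathcal H(\beta,M)}\int_BR_n(t,f,z)\,dz\asymp n^{-18\beta/(14\beta+7)}.
$$

With Gaussian errors and $n^2$ observations, the minimax rate is $n^{-2\beta/(\beta+1)}$ (Stone, 1980). The heat equation attains it for $\beta\le2$. Mean curvature motion is therefore polynomially suboptimal on all the classes considered. At $\beta=2$ it loses a factor of order $n^{32/105}$.

If $\mathbb E|\epsilon_i|^3<\infty$, the truncation in $R_n$ can be dropped. Indeed, the proof gives $\mathbb P(|\widehat f_t(z_0)-f(z_0)|>1)=O(n^{-10})$ at the optimal time. Since $|\widehat f_t|\le\max_i|Y_i|$, Hölder's inequality bounds the contribution of this event by $O(n^{-2})$.

## 4. Concluding remarks

Theorem 1 and the upper bound in Theorem 2 use only the data in a shrinking neighbourhood of $z_0$. They therefore also describe the flow inside the smooth parts of an image with edges. We have not studied the error at the edges themselves.

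Two further questions remain. The first is whether the normalized variance in Theorem 1 converges. The scaling limit of gradient percolation constructed by Garban et al. (2018) suggests that it does. The second concerns other interpolation rules, such as the bilinear one. Our exponents rely on results for the triangular lattice, and extending them is tied to the universality problem in planar percolation.

## 5. Appendix: Proofs of the theoretical results

**Proof of Proposition 1.** The union of $D$ and the components of $\{u_0\ge0\}$ that meet it is a compact connected subset of $O$. It lies at positive distance from the remaining components. A smooth Jordan curve that surrounds it closely enough lies in $O\cap\{u_0<0\}$. This curve bounds a smooth region $D^*$ with $D\subset D^*\subset O$.

There are finitely many components of $\{u_0\ge0\}$ in $D^*$. Fill their holes and keep the maximal sets so obtained. These lie in the interiors of disjoint smooth regions $E_j\subset\operatorname{int}D^*$, each of area less than $\pi d^2$. By compactness, $u_0\le-c<0$ on $D^*\setminus\bigcup_j\operatorname{int}E_j$.

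Apply (F2). Whenever some $E_j$ shrinks to a point, the bound $u\le-c$ extends to that point by continuity, and we restart (F2) with the remaining curves. By (F1), all $E_j$ have vanished at time $d^2/2$. Hence $u(t,\cdot)\le-c$ on $D_t^*\supset D_t$ for $t\ge d^2$. ∎

### Notation and percolation estimates

From now on lengths are multiplied by $n$ and times by $n^2$. We use orthonormal coordinates $(x,y)$ with origin at $z_0$, not necessarily aligned with the lattice. Fix a level $\ell$, and put $m=f-\ell$ and $H=nt^{1/2}$. The function $U=u_0-\ell$ interpolates the values $m(i)+\epsilon_i$. We now write $u$ for the flow started from $U$, so that
$$
\widehat f_t(z_0)-\ell=u(H^2,0).
$$
Positive constants $c,C$ may change from line to line, and all statements are for large $n$. In Lemmas 1–3 the constants depend only on the error law.

Almost surely $U$ vanishes at no site. Its zero set then consists of disjoint simple polygonal curves, which cross edges transversally and across which $U$ changes sign. Call a site positive or negative according to the sign of $U$. Every triangle met by a path in $\{U\ge0\}$ has a positive vertex, and these vertices form a connected set.

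The signs form an independent site percolation on the triangular lattice. The characteristic length at parameter $p$ is of exact order $|p-1/2|^{-4/3}$. This follows from Kesten (1987) and the sharp four-arm estimate of Du et al. (2022, Theorem 1.3), which refines Smirnov and Werner (2001). Connection probabilities decay exponentially above this length, uniformly in $p$, and Russo–Seymour–Welsh bounds hold below it (Nolin, 2008b, Sections 3 and 7).

With (A1), monotonicity and Harris' inequality, these results take the following form. Let $\delta>0$ be small, let $\Lambda=\delta^{-4/3}$, and let "near" mean at all sites within distance $2$.

**(P1)** Suppose that $m\le-\delta$ near a set $B$, and let $r\ge\Lambda$. The probability that a given square of side $r$ meets a path in $B\cap\{U\ge0\}$ of diameter at least $r$ is at most $Ce^{-cr/\Lambda}$.

**(P2)** Fix $K$. Suppose that $m\ge-K\delta$ near a rectangle whose sides lie between $\Lambda/K$ and $K\Lambda$. Then a positive lattice path crosses it in a prescribed direction with probability at least $c_K>0$.

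Both statements also hold with the signs reversed.

For a slope $g>0$, put
$$
\lambda=\log n,\quad \xi=g^{-4/7},\quad w=\xi\lambda^6,\quad L=H\lambda^2,\quad \sigma^2=\xi^3/H,\quad W=[-10L,10L]^2.
$$
Note that $(g\xi)^{-4/3}=\xi$. Lemmas 1–3 concern arbitrary sequences that satisfy the following conditions.

**(B1)** $\xi\ge n^{1/2}$ and $n^{\eta}\xi\le H\le n^{1-\eta}$, for a fixed $\eta>0$.

**(B2)** $m(0)=o(gw)$ and $\sup_W|\nabla m-(0,g)|=o(gw/L)$.

By (B1), $W$ lies in the observation square, $w^2/H\ge1$, and $\lambda w^2/H=o(\sigma)$. Let $\zeta(x)=-m(x,0)/g$. By (B2), $\zeta=o(w)$ and $m(x,y)=gy+o(gw)$ uniformly on $W$. Moreover, for $|a|\le9L$,
$$
|m(x,y)-g(y-\zeta(a))|\le gw^2/L=o(g\xi)\qquad\text{if } |x-a|\le11w,\ |y|\le11w. \tag{3}
$$

We work in the strip $|y|\le10w$. A *slab* is the part of the strip over an interval of abscissas, and a *column* is a slab of width $\xi$. A *gate* is a simple path along lattice edges that crosses the strip from bottom to top, and along which $U$ is first negative, then zero at one point, and then positive.

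Let $\Sigma(a,r)$ be the slab over $[a-3r,a+3r]$. For $|a|\le9L$ and $10\xi\le r\le w$, let $G(a,r)$ be the event that the following hold.

1. No path in $\Sigma(a,r)\cap\{U\ge0\}$ joins the heights $\zeta(a)-r/4$ and $\zeta(a)-r/2$. No path in $\Sigma(a,r)\cap\{U\le0\}$ joins the heights $\zeta(a)+r/4$ and $\zeta(a)+r/2$.
2. Each of the six slabs of width $r$ that make up $\Sigma(a,r)$ contains a gate.

Let $\mathcal G$ be the event that $G(kw,w)$ holds for all integers $k$ with $|k|w\le9L$, together with the following.

3. All paths in $W\cap\{y\le-w,\ U\ge0\}$ and in $W\cap\{y\ge w,\ U\le0\}$ have diameter less than $w$.

**Lemma 1.** *(a) A column in $\Sigma(a,w)$ contains a negative path from the bottom to height $\zeta(a)+2\xi$ with probability at least $c$. The same holds for a positive path from the top to height $\zeta(a)-2\xi$.*

*(b) $\mathbb P(G(a,r)^c)\le Ce^{-cr/\xi}$ and $\mathbb P(\mathcal G^c)\le n^{-10}$.*

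*Proof.* (a) Build the path from vertical crossings of overlapping $\xi\times2\xi$ rectangles and horizontal crossings of their overlaps. Each crossing has probability at least $c$, by (3) and (P2). If a crossing at depth $k\xi$ below $\zeta(a)$ fails, with $k$ large, duality gives a positive path of diameter at least $\xi/2$ in a region where $m\le-ckg\xi$. By (P1), this has probability at most $C\exp(-ck^{4/3})$. These bounds are summable, so Harris' inequality proves the claim. The positive case is symmetric.

(b) By (P1), property 1 fails with probability at most $Ce^{-cr/\xi}$, and property 3 fails with probability at most $Cn^2e^{-c\lambda^6}$.

For property 2, consider only the sites near one column. Let $N$ be the set of negative sites joined by a negative path to a site with $y\le-10w$. Let $\bar N$ consist of $N$, its neighbours, and the sites with $y\le-10w$. The sites of $\bar N\setminus N$ are positive, and conditioning on $N$ does not affect the sites outside $\bar N$. By (a), with probability at least $c$ the set $N$ crosses the column from the bottom to height $\zeta(a)$.

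Condition on such an $N$ and resample the signs in $\bar N$. The new configuration has the original law. By (a), (P2) and Harris' inequality, with probability at least $c$ it contains both a positive path from the top to height $\zeta(a)-\xi$ and a positive horizontal crossing between the heights $\zeta(a)-\xi$ and $\zeta(a)$. Together these give a lattice path from the top to $N$. Stop it at its first site in $\bar N$. Unless it starts in $N$, the stopped path is positive in the original configuration and ends next to $N$.

Hence, with probability at least $c$, the strip is crossed near this column by negative sites followed by positive sites. If property 1 holds, neither part can cross the strip alone, and we obtain a gate. A slab of width $r$ contains at least $cr/\xi$ separated columns, and these are independent. This proves the first bound. The second follows by a union bound. ∎

### The front and its height

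On $G(a,r)$, two disjoint gates in $\Sigma(a,r)$ bound a *cell* of the strip. The zero curve through the first gate enters the cell. Inside the cell it is joined to the top within $\{U\ge0\}$ and to the bottom within $\{U\le0\}$. By property 1, it therefore stays in $|y-\zeta(a)|<r/2$. It can leave only through the zero of the second gate. This arc splits the cell into a lower and an upper part, with $U<0$ just below the arc and $U>0$ just above it.

On $\mathcal G$, choose a gate $\pi_k$ over each interval $[2kw,(2k+1)w]\subset[-9L,9L]$. The arcs between consecutive gates form a simple curve $\Gamma\subset\{|y|<w\}$, which we call the *front*. It crosses each $\pi_k$ exactly once.

The *backtracking* of an oriented arc is the maximum of $x(p)-x(p')$ over all points $p,p'$ such that $p$ precedes or equals $p'$. The backtracking of $\Gamma$, oriented from left to right, is at most $3w$.

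We need a description of the area under $\Gamma$ that is both local and monotone. Put $\chi_r(x,y)=1$ if every path in $\Sigma(x,r)$ from $(x,y)$ to the top meets either the bottom or a component of $\{U\le0\}\cap\Sigma(x,r)$ that touches the bottom. Otherwise put $\chi_r(x,y)=0$. Define
$$
A_r(x)=\int_{-w}^w\chi_r(x,y)\,dy-w,\qquad A=A_w.
$$
The variable $A_r(x)$ is a decreasing function of $U$. It depends only on the sites within horizontal distance $3r+2$ of $x$.

If $(x,y)$ lies in a cell contained in $\Sigma(x,r)$, then $\chi_r(x,y)$ equals $1$ in the lower part and $0$ in the upper part. Indeed, the lower part is enclosed by the bottom and a nonpositive path attached to it, and no nonpositive path can enter the upper part. Consequently,
$$
A(x)=A_r(x)\quad\text{and}\quad|A(x)-\zeta(x)|\le r\qquad\text{on }G(x,r). \tag{4}
$$
On $\mathcal G$, for almost every $|x|\le8L$, the number $A(x)+w$ is the measure of the set of $y\ge-w$ for which $(x,y)$ lies below $\Gamma$.

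Finally, let $p_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$, and define
$$
\phi=p_{H^2}\mathbf 1_{[-L,L]},\qquad S=\int\phi(x)A(x)\,dx.
$$

The next lemma is the reduction of the flow to a linear smoother.

**Lemma 2.** *Let $\Delta=C_0\lambda w^2/H$, where $C_0$ is a large constant. On $\mathcal G$,*
$$
S>\Delta\ \Longrightarrow\ u(H^2,0)<0,\qquad\qquad S<-\Delta\ \Longrightarrow\ u(H^2,0)>0.
$$

*Proof.* The argument is deterministic. Applying it to $-U(x,-y)$ turns the first implication into the second, so we prove only the first. Put $\tau=18w^2\lceil5\log_2n\rceil$.

*Step 1: removing small components.* For $j=7,8$, let $O_j$ be the open Jordan domain bounded by the following curves: $\Gamma$; the lower halves of the gates closest to $x=\pm jL$, prolonged vertically downwards; and the line $y=-jL$.

Consider a path in $\{U\ge0\}$ through a point of $O_8$. It cannot reach $\Gamma$ from below, and it cannot meet the lower half of a gate. By property 3, its excursions in $\{y\le-w\}$ have diameter less than $w$. It therefore either stays in $\{y\le-w\}$, or stays in the lower part of one cell and above $y=-2w$. In both cases its diameter is at most $5w$. Proposition 1 gives
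$$
u(\tau,\cdot)<0\ \text{ on }D_\tau\qquad\text{for every smooth region }D\subset O_7. \tag{5}
$$

*Step 2: a thin barrier and its area.* Take two gates $\pi_j,\pi_k$ with $j<k$ in $|x|\le6L$. Follow $\pi_j$ from its last visit to the line $y=-2w$ up to $\Gamma$, then follow $\Gamma$, and descend along $\pi_k$ until that line is reached. This arc and its mirror image in the line bound a polygon $P_{jk}$.

The interior of $P_{jk}$ lies in $O_7$. Between the slabs of the two gates, its vertical sections have measure $2(A(x)+2w)$ almost everywhere. All these polygons lie in the one given by the two extreme gates, which we call $P$.

In the interior of each $P_{jk}$, choose a smooth region $D^{jk}$ that misses area at most $1$. Next, move the sides of $P$ slightly inwards and round the corners. This gives a smooth region $D\subset O_7$ with the following properties:

- it is symmetric about $y=-2w$ and contains every $D^{jk}$;
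- its upper boundary arc has backtracking at most $4w$;
- its boundary has length at most $n^3$.

The last property can be arranged because $W$ contains only $O(n^2)$ triangles.

Let $I\subset[-5L,5L]$ be an interval. Apply (F1) to the largest $D^{jk}$ whose two slabs lie over $I$. It stays over $I$, it stays inside the evolving $D$, and it loses area at most $2\pi\tau$. Hence
$$
|D_\tau\cap\{x\in I\}|\ge2\int_I(A+2w)\,dx-C\tau. \tag{6}
$$
If there is no such $D^{jk}$, then $|I|\le Cw$ and (6) is trivial.

*Step 3: the barrier straightens.* Write $\bar y=y+2w$, so that $|\bar y|\le3w$ on $D_t$. Parametrize $\partial D_t$ by $\alpha\in\mathbb R/2\pi\mathbb Z$ in such a way that $\alpha\mapsto-\alpha$ is the reflection and $[0,\pi]$ is the upper arc. The flow preserves this symmetry. Since the curve stays embedded, it meets the axis only at $\alpha=0$ and $\alpha=\pi$.

We claim that if the backtracking of the upper arc is at most $\delta\in(0,4w]$ at some time, then it is at most $\delta/2$ after a further time $18w^2$. Put $\kappa=\delta/(36w^2)$ and $F_\pm=\pm x+\kappa\bar y^2$, and let
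$$
Z(t)=\max_{0\le\alpha\le\alpha'\le\pi}\{F_+(\alpha,t)+F_-(\alpha',t)\}-18\kappa w^2.
$$
Initially $Z\le\delta$. At all times the backtracking is at most $Z+\delta/2$.

Suppose that $Z(t)>0$. Then every maximizing pair has $\alpha<\alpha'$. Thus $\alpha$ and $\alpha'$ are local maxima of $F_+$ and $F_-$ on the closed curve. At the endpoints $0$ and $\pi$, this holds because $F_\pm$ are even. At such a maximum,
$$
|\partial_sx|=2\kappa|\bar y|\,|\partial_s\bar y|\le\tfrac23|\partial_s\bar y|,
$$
and so $(\partial_s\bar y)^2\ge1/2$. The coordinates satisfy $\partial_t=\partial_s^2$ along the flow, whence
$$
\partial_tF_\pm=\partial_s^2F_\pm-2\kappa(\partial_s\bar y)^2\le-\kappa.
$$
Therefore $Z$ decreases at rate at least $2\kappa$ while it is positive. It is nonpositive after time $\delta/(2\kappa)=18w^2$, which proves the claim. By iteration, the backtracking at time $\tau$ is at most $4wn^{-5}\le n^{-4}$.

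By (6), $D_\tau$ meets both $\{x\le-4L\}$ and $\{x\ge4L\}$. The endpoints of its upper arc thus lie on opposite sides of $[-3L,3L]$. For $|x|\le3L$, let $v_1(x)$ and $v_2(x)$ be the lowest and highest points of this arc over $x$. Between those two points the arc stays within horizontal distance $n^{-4}$ of $x$. Fubini's theorem and the length bound give
$$
\int(v_2-v_1)\,dx\le2n^{-4}n^3\le1.
$$

Since $v_1$ is lower semicontinuous, there is a smooth function $v$ with $-2w\le v\le v_1$ and $\int(v_1-v)\le1$. By (6), $\int_Iv\ge\int_IA-C\tau$ for every interval $I\subset[-3L,3L]$. The kernel $\phi$ is a mixture of indicators of intervals, with total weight $\phi(0)\le C/H$. Hence
$$
\int\phi v\,dx\ge S-C\tau/H. \tag{7}
$$

Now apply (5) to $D$, and also to the round discs of radius $L$ in $[-5L,5L]\times[-6L,-w]$. The radii of these discs decrease by at most $2\tau/L\le w$. It follows that
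$$
u(\tau,x,y)<0\qquad\text{for }|x|\le3L,\quad-3L\le y\le v(x). \tag{8}
$$

*Step 4: a graphical barrier.* Inside the set in (8), choose a smooth region $D'$ that is symmetric about $y=-L$. We take its upper boundary to be a graph that agrees with the graph of $v$ over $[-2L,2L]$ and is vertical only at its two ends. Restart the clock, and evolve $D'$ for the time $T=H^2-\tau$.

The tangent angle $\theta$ of the upper arc satisfies $\partial_t\theta=\partial_s^2\theta$, with boundary values $\pm\pi/2$. Hence $|\theta|<\pi/2$ in the interior, and the arc remains a graph $y=V(t,x)$. This graph covers $[-L,L]$, because $D'$ contains the discs of radius $L/2$ centred at $(\pm L,-L)$ and these survive beyond time $T$. By (F2) and (8), it suffices to prove that $V(T,0)>0$.

Consider
$$
F=t\theta^2+2y^2,\qquad\Psi=8w^2+4L^2e^{t/H^2}\frac{\cosh(x/H)}{\cosh(L/H)}.
$$
On the arc we have
$$
(\partial_t-\partial_s^2)F\le\theta^2-4\sin^2\theta\le0,\qquad(\partial_t-\partial_s^2)\Psi=\frac{\Psi-8w^2}{H^2}\sin^2\theta\ge0.
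$$
Also $F\le\Psi$ for $t=0$, $|x|\le L$, and for $|x|=L$, $t\le T$. By the maximum principle, $F\le\Psi$ on $|x|\le L$. For $|x|\le L/2$ we have $\Psi\le8w^2+CL^2e^{-\lambda^2/2}\le9w^2$. Therefore
$$
|V|\le3w,\qquad|\theta|\le3w\,t^{-1/2}\qquad(|x|\le L/2,\ 0<t\le T). \tag{9}
$$

*Step 5: linearization.* The graph satisfies $\partial_tV=\partial_x\theta$ and $\partial_xV=\tan\theta$. Let $\psi(t,x)=\omega(x/L)\,p_{T-t}(x)$, where $\omega$ is a fixed smooth cutoff that equals $1$ on $[-1/4,1/4]$ and is supported in $[-1/2,1/2]$. Integration by parts gives
$$
\frac d{dt}\int\psi V\,dx=\int(\partial_t\psi+\partial_x^2\psi)V\,dx+\int\partial_x\psi\,(\tan\theta-\theta)\,dx.
$$
The first integrand is supported in $|x|\ge L/4$. Its total contribution is smaller than any power of $1/n$.

For $t\ge t_1=9w^2$, (9) gives $|\theta|\le1$, and so $|\tan\theta-\theta|\le|\theta|^3$. Since $\|\partial_x\psi(t,\cdot)\|_1\le C(T-t)^{-1/2}$, the second term contributes at most
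$$
C\int_{t_1}^T(T-t)^{-1/2}w^3t^{-3/2}\,dt\le Cw^2/H.
$$
Thus $V(T,0)=\int\psi(t_1,x)V(t_1,x)\,dx+O(w^2/H)$.

On the initial period we use only $|\theta|\le\pi/2$, which gives
$$
\Big|\int\psi(t_1,x)\{V(t_1,x)-v(x)\}\,dx\Big|\le\frac\pi2\,t_1\|\partial_x\psi(t_1,\cdot)\|_1\le Cw^2/H.
$$
Finally, $\|\psi(t_1,\cdot)-\phi\|_1\le C\tau/H^2$ and $|v|\le2w$. Combining these bounds with (7) yields $V(T,0)\ge S-C\tau/H$. This is positive when $S>\Delta$. ∎

The last lemma describes the law of $S$.

**Lemma 3.**

*(a) $\mathbb ES=\int\phi\zeta\,dx+O(w^2/H)$.*

*(b) $c\sigma^2\le\operatorname{Var}S\le C\sigma^2$.*

*(c) $(S-\mathbb ES)/(\operatorname{Var}S)^{1/2}$ converges in law to $N(0,1)$, and $\mathbb P(|S-\mathbb ES|>q\sigma)\le Ce^{-cq}$ for all $q\ge0$.*

*(d) Changing $\ell$ by $O(g\sigma)$ changes $\operatorname{Var}S$ by $o(\sigma^2)$.*

*Proof.* (a) Partition $[-L,L]$ into intervals of length between $w$ and $2w$. Let $I$ be one of them, with midpoint $a$. Choose sites $i^\pm=(x^\pm,y^\pm)$ within distance $1$ of the points $(a,\ \zeta(a)\pm(w^2/L+1))$. Define $U^\pm$ and $A^\pm$ as before, with $m$ replaced by $g(y-y^\pm)$. Here we use the same errors, extended independently to the whole triangular lattice. These two linear functions satisfy (B2). By (3) and monotonicity, $A^-\le A\le A^+$ on $I$.

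The triangulation is invariant under point reflection in a site, and the errors are symmetric. Hence $\tilde U(z)=-U^\pm(2i^\pm-z)$ has the same law as $U^\pm$.

Suppose that $\mathcal G$ holds for both $U^\pm$ and $\tilde U$. The reflected front of $\tilde U$ is a zero curve of $U^\pm$ in $|y|<2w$, and it crosses all gates in $|x|\le6L$. It therefore coincides there with the front of $U^\pm$. With $\tilde A$ the height function of $\tilde U$, this gives
$$
A^\pm(x)+\tilde A(2x^\pm-x)=2y^\pm\qquad\text{for almost all }|x-a|\le2w.
$$
Integrate over the translate of $I$ centred at $x^\pm$ and take expectations. We obtain $\mathbb E\int_IA^\pm=|I|y^\pm+O(w)$, and hence
$$
\int_I(\mathbb EA-\zeta)\,dx=O\big(w(w^2/L+1)\big).
$$
Multiply by $\phi(a)$ and sum over $I$. The total is $O(w^2/L+1)$. Replacing $\phi(a)$ by $\phi(x)$ costs at most $Cw^2$ times the total variation of $\phi$, which is $O(w^2/H)$.

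(b) By (4) and Lemma 1, $\|A(x)-\zeta(x)\|_4\le C\xi$. Truncate $A_r(x)-\zeta(x)$ to $[-r,r]$. The truncated variable agrees with $A(x)-\zeta(x)$ on $G(x,r)$, so their $L^2$ distance is at most $C\xi e^{-cr/\xi}$.

For $70\xi\le|x-x'|\le7w$, take $r=|x-x'|/7$. The truncated variables at $x$ and $x'$ are then independent, and we obtain
$$
|\operatorname{Cov}(A(x),A(x'))|\le C\xi^2e^{-c|x-x'|/\xi}. \tag{10}
$$
For smaller distances, (10) follows from the Schwarz inequality. For larger distances, the covariance is zero. Integrating (10) gives $\operatorname{Var}S\le C\xi^3/H$.

For the lower bound, let $J\subset[-H,H]$ be an interval of length $\xi$ with midpoint $a$. Consider negative paths from the bottom to height $\zeta(a)+2\xi$ in the two columns adjacent to $J$. Join them by a negative horizontal crossing of the three columns, between the heights $\zeta(a)+\xi$ and $\zeta(a)+2\xi$. By Lemma 1(a), (P2) and Harris' inequality, this arch exists with probability at least $c$. It forces $A\ge\zeta(a)+\xi$ on $J$. In the same way, an inverted positive arch forces $A\le\zeta(a)-\xi$ on $J$ with probability at least $c$. Thus
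$$
\operatorname{Var}\int_J\phi A\,dx\ge c\xi^4/H^2.
$$
Integrals of $\phi A$ are decreasing functions of the errors, so they are nonnegatively correlated by Harris' inequality. Summing over $\lfloor H/\xi\rfloor$ disjoint intervals $J$ proves the lower bound.

(c) Partition $[-L,L]$ into intervals of length between $7w$ and $14w$. Let $X_j$ be the centred integrals of $\phi A$ over these intervals. They are $1$-dependent and bounded by $Cw^2/H=o(\sigma)$. By Harris' inequality, $\sum_j\mathbb EX_j^2\le\operatorname{Var}S$.

By the Berry–Esseen theorem for $1$-dependent variables (Chen and Shao, 2004), the Kolmogorov distance to the normal law is at most
$$
C\sigma^{-3}\sum_j\mathbb E|X_j|^3\le\frac{Cw^2}{H\sigma}\to0.
$$
The tail bound follows from Bernstein's inequality, applied separately to the even and the odd indices.

(d) Let $A'$ correspond to the new level, which still satisfies (B2), and put $E=A'-A$. By monotonicity, $E$ has a deterministic sign. Part (a) then gives $\int\phi\,\mathbb E|E|=O(\sigma)=o(\xi)$. Since $\|E(x)\|_4\le C\xi$, Hölder's inequality gives $\int\phi\,\mathbb EE^2=o(\xi^2)$.

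The proof of (10) also applies to $E$. Splitting the covariance integral at $|x-x'|=K\xi$, we find
$$
\operatorname{Var}\int\phi E\,dx\le\frac{CK\xi}{H}\int\phi\,\mathbb EE^2\,dx+Ce^{-cK}\sigma^2.
$$
Letting $n\to\infty$ and then $K\to\infty$ shows that this variance is $o(\sigma^2)$. Together with (b), this proves the claim. ∎

### Proofs of the theorems

In both proofs the $y$-axis points along $\nabla f(z_0)$, and $g=|\nabla f(z_0)|/n$, where the gradient is taken in the original units. If the gradient vanishes, the direction is arbitrary. Let $\bar f=\int\phi(x)f(x,0)\,dx\big/\int\phi$. Then
$$
g\int\phi\zeta\,dx=(\ell-\bar f)\int\phi\,dx,\qquad\int\phi\,dx\to1. \tag{11}
$$

**Proof of Theorem 1.** Here $\xi\asymp n^{4/7}$ and $n^{4/7+\eta/2}\le H\le Cn^{26/35}$, so (B1) holds with a smaller $\eta$. On $W$, the gradient of $m$ varies by $O(L/n^2)$. This is $o(gw/L)$, because $t=o(n^{-3/7})$. Hence (B2) holds whenever $\ell=f(z_0)+O(t+g\sigma)$.

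Write $S_\ell$ for the variable $S$ at level $\ell$, and put $s_n=g(\operatorname{Var}S_{\bar f})^{1/2}$. By Lemma 3(b),
$$
s_n^2\asymp g^2\sigma^2=g^{2/7}/H=|\nabla f(z_0)|^{2/7}n^{-9/7}t^{-1/2}.
$$
The kernel $p_{H^2}$ has variance $2H^2$. Taylor's theorem therefore gives
$$
\bar f=f(z_0)+t\,e^\top\nabla^2f(z_0)\,e+o(t).
$$
The remainder is $o(s_n)$, since $t=O(n^{-18/35})$ implies $t=O(s_n)$.

Fix $q\in\mathbb R$ and take $\ell=\bar f+qs_n$. By Lemmas 1 and 2,
$$
\mathbb P(S_\ell>\Delta)-n^{-10}\le\mathbb P(\widehat f_t(z_0)<\ell)\le\mathbb P(S_\ell\ge-\Delta)+n^{-10}.
$$
By (11) and Lemma 3, $gS_\ell/s_n$ converges in law to $N(q,1)$. Also $g\Delta/s_n\to0$. Both bounds therefore converge to the standard normal distribution function at $q$. ∎

**Proof of Theorem 2.** Put $h=n^{-9/(14b+7)}$ and $\rho=h^b$, so that the claimed rate is $\rho^2$. Constants may now also depend on $\beta$ and $M$. Since $1<b\le2$,
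$$
\rho^{-4/3}\le n^{-c}\,nh,\qquad\rho^{4/3}(nh)^2\le n^{1-c},\qquad n^{-2/7}/(nh)=\rho^2. \tag{12}
$$

*Upper bound.* Take $t=h^2$, so that $H=nh$. We show that, uniformly in $f$ and in $z_0$ in compact subsets of $(0,1)^2$,
$$
\mathbb P(\widehat f_t(z_0)\ge f(z_0)+q\rho)\le Ce^{-cq}+n^{-10},\qquad C\le q\le\lambda^2. \tag{13}
$$
The lower tail follows by changing signs. Integrating the two tails then gives $R_n\le C\rho^2$. The lemmas hold along arbitrary sequences, so they may be applied uniformly in $f$, $z_0$ and $q$.

Suppose first that $g\ge\rho^{7/3}\lambda^{-2}$. Then $cn^{4/7}\le\xi\le\rho^{-4/3}\lambda^2$, and (B1) follows from (12). Moreover, $gw=g^{3/7}\lambda^6\ge\rho\lambda^5$. On $W$, the gradient of $m$ varies by at most $C(L/n)^b/L\le C\rho\lambda^4/L$. Thus (B2) holds for $\ell=f(z_0)+q\rho$.

We have $|\bar f-f(z_0)|\le C\rho$, and (12) gives $g\sigma\le C\rho$. By (11) and Lemma 3(a), $\mathbb ES-\Delta\ge cq\sigma$ once $q$ exceeds a constant. Lemmas 1, 2 and 3(c) now give (13).

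Suppose next that $g<\rho^{7/3}\lambda^{-2}$. Put $d=\rho^{-4/3}\lambda^2$, so that $gd\le\rho$ and $d=o(H)$. For a suitable constant $K$,
$$
f(z)-f(z_0)\le Q(z):=gy+K\rho(1+|z|^2/H^2)
$$
on the observation square. The set $D=\{Q\le4K\rho\}$ is a round disc. Its radius $R$ is at most $C(gH^2/\rho+H)$, which is $o(n)$ by (12). The squared radius decreases at rate $2$, so $D_{H^2}=\{Q\le2K\rho\}$. This set contains the origin.

On the concentric disc of radius $R+4d$,
$$
Q\le4K\rho+K\rho(8Rd+16d^2)/H^2\le C'\rho.
$$
Take $\ell=f(z_0)+(C'+1)\rho$, so that $m\le-\rho$ on that disc. By (P1), with probability at least $1-n^{-10}$, all components of $\{U\ge0\}$ that meet the concentric disc of radius $R+2d$ have diameter at most $d$. Proposition 1 then gives $\widehat f_t(z_0)<\ell$, which proves (13).

*Lower bound.* Since $b>1$, we can choose $\eta>0$ with $n^{-6/7-3\eta/4}\ge\rho^2$. Let $K$ be a large constant. It suffices to consider an arbitrary sequence $t=t_n$ that stays in one of the following three ranges.

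(i) Let $t\le n^{-6/7+\eta}$. Take $f=0$ and $H=nt^{1/2}$. Take $\ell=-\max\{H,H_0\}^{-3/4}$, where $H_0$ is a large constant.

If $H\ge H_0$, divide $[-6H,6H]^2$ into horizontal strips of width $H/10$, and likewise into vertical strips. By (P2) and Harris' inequality, with probability at least $c$ all strips are crossed lengthwise by negative paths. Proposition 1 then applies with $d=H$, with $D$ the centred disc of radius $2H$, and with $O$ the centred disc of radius $4H$.

If $H<H_0$, then with probability at least $c$ all sites within distance $2H_0+2$ of the origin are negative, and (F2) applies directly.

In both cases $\mathbb P(\widehat f_t(z_0)<\ell)\ge c$. Hence $R_n\ge c\ell^2\ge cn^{-6/7-3\eta/4}\ge c\rho^2$.

(ii) Let $n^{-6/7+\eta}\le t\le Kh^2$. Take a fixed nonconstant linear function $f\in\mathcal H(\beta,M)$. Theorem 1 applies, because $h^2\le n^{-18/35}$. With (12), it gives $R_n\ge cs_n^2\ge c_K\rho^2$.

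(iii) Let $t\ge Kh^2$. In the original coordinates, take $f(z)=-a|z-z_0|^b$, which belongs to $\mathcal H(\beta,M)$ for a small fixed $a>0$. Take $\ell=-a\rho$. Then $m\le-a\rho$ at distance more than $2nh$ pixels from $z_0$.

By (P1) and (12), with probability tending to one, all components of $\{U\ge0\}$ in the observation square have diameter at most $Cnh$ pixels. The extension by reflection at most doubles these diameters. If $K$ is large, Proposition 1, applied to large discs, gives $\widehat f_t<-a\rho$ everywhere. Since $f(z_0)=0$, we obtain $R_n\ge c\rho^2$. ∎

**Proof of Corollary 1.** The upper bound follows from the uniformity in (13). For the lower bound we use the same three ranges of $t$. The estimate in (i) is uniform over $B$, and the estimate in (ii) can be integrated by Fatou's lemma.

In range (iii), take instead $f(z)=a\rho\cos(z_1/h)\cos(z_2/h)$. This lies in $\mathcal H(\beta,M)$ for small $a$, because $\beta\le2$. Take $\ell=a\rho/2$. The zero lines of $f$ form a square grid. In corridors of width $cnh$ pixels around these lines, $m\le-a\rho/4$. By (P1) and (12), with probability tending to one, all components of $\{U\ge0\}$ have diameter at most $Cnh$ pixels. As before, this gives $\widehat f_t<a\rho/2$ everywhere if $K$ is large. Since $f\ge3a\rho/4$ on a fixed proportion of $B$, the integrated risk is at least $c\rho^2$. ∎
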